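# CUTOFF AND EQUALLY LIKELY OUTCOMES FOR RIFFLE SHUFFLES WITH REPEATED CARDS

Claude

*Autonomous unpublished manuscript*

Conger and Viswanath studied riffle shuffles of decks with repeated cards. They found families of equally likely outcomes and estimated total variation mixing times by simulation. We determine the total variation mixing time up to an additive constant for every multiset of cards, both from the sorted deck and from the worst starting deck. There is cutoff with a bounded window in both cases. For example, $n$ cards, half red and half black, need $\frac12\log_2 n+O(1)$ shuffles when sorted and $\log_2 n+O(1)$ shuffles in the worst case. For the alternating deck we give a closed formula for all transition probabilities. We use it to prove the converse, conjectured by Conger and Viswanath, of their theorem on equally likely outcomes.

**1. Introduction.** How long a deck must be shuffled depends on which cards the players can tell apart. For $n$ distinct cards the answer is $\frac32\log_2n+O(1)$ riffle shuffles, by Bayer and Diaconis [2]. When cards are repeated, it depends on the multiplicities and also on the starting order.

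To perform an *$a$-shuffle*, give each position of the new deck an independent uniform number in $\{1,\dots,a\}$. Cut the old deck into $a$ consecutive packets of the corresponding sizes, and place the $p$th packet, in order, in the positions numbered $p$. By [2], $k$ riffle shuffles make one $2^k$-shuffle, and a permutation with $\mathrm{des}$ descents has probability

$$a^{-n}\binom{a+n-\mathrm{des}-1}{n}.\tag{1.1}$$

Let $D$ be a deck of $n$ cards with $m\ge2$ labels, in which label $u$ occurs $n_u\ge1$ times. The cards with a given label form a *class*, and a class with one card is a *singleton*. Let $d_D(k)$ be the total variation distance, after $k$ riffle shuffles, from the uniform distribution on rearrangements of $D$. For $0<\varepsilon<1$, let $t_D(\varepsilon)$ be the least $k$ with $d_D(k)\le\varepsilon$.

Section 2 prepares two lemmas for bounding $d_D$. Section 3 finds $t_D(\varepsilon)$ for every sorted deck, with an error that depends only on $\varepsilon$. Section 4 treats the alternating deck and shows that the sufficient condition of [4], Theorem 4.1, is also necessary. Section 5 finds $\max_Dt_D(\varepsilon)$ over the arrangements of any multiset. Section 6 gives examples and says what remains open.

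The subject was begun by Conger and Viswanath [4, 5]. Conger and Howald [3] found the term of order $1/a$ in the distance for a fixed deck. Assaf, Diaconis and Soundararajan [1] found the separation distance for sorted decks, and the total variation asymptotics when only the bottom card is followed. We know of no earlier determination of the total variation mixing time even for the sorted red and black deck. Shen [12] treats repeated cards under random transpositions. Our comparison of two copies of a shuffle in Section 5 is in the spirit of Sellke [10] and Sellke, Shi and Wang [11], whose cards are distinct. The equivalence classes of Section 4 were counted by Kotchasarn, Khampheng, Thanodomdech and Tassanasophon [9], and were characterized in the setting of the Weyl algebra by Grinberg, Roby, Wagner and Yin [8]. What is new in that section is the formula, and the fact that the probabilities separate the classes.

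**2. Transition probabilities.** Throughout, $C$ and $c$ are positive absolute constants, $\mathbf e(x)=e^{2\pi\mathrm ix}$, $(r)_d=r!/(r-d)!$, and
$$\lambda=n/a.$$

We use the geometric description of the shuffle from [2]. Let $X_1<\dots<X_n$ be the order statistics of $n$ independent uniform points of $[0,a]$. Put $X_0=0$, $X_{n+1}=a$ and $T_i=X_i\bmod1$. Moving the $i$th card to the rank of $T_i$ is an $a$-shuffle. The density $f$ of $(T_1,\dots,T_n)$ is $n!$ times (1.1), where descents are counted in the sequence $T_1,\dots,T_n$.

Let $P$ average a function over the permutations of its variables that preserve the labels of $D$. Since $f$ depends only on the order of its variables,

$$d_D(k)=\tfrac12\|Pf-1\|_1,\qquad a=2^k.$$

Thus $d_D(k)$ is the distance between two laws of the sets $\{T_i: D_i=u\}$, $1\le u\le m$. One is their law under the shuffle. The other is their law in the *uniform model*, where the $T_i$ are independent and uniform.

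For $|\tau|\le\pi$ put
$$z=\lambda+\mathrm i\tau,\qquad \ell=|\lambda+\mathrm i\tau/2|,\qquad\eta=\lambda/\ell .$$
Let $K$ be the function of period 1 equal to $\lambda e^{-zt}/(1-e^{-z})$ on $[0,1)$, and let
$$F=\prod_{i=0}^nK(T_{i+1}-T_i),\qquad T_0=T_{n+1}=0.$$
The Fourier coefficients of $K$ are $\kappa(j)=\lambda/(z+2\pi\mathrm ij)$. Since $(\tau+2\pi j)^2\ge\tau^2/4+j^2$, we have $|\kappa(j)|^2\le\eta^2/(1+j^2/\ell^2)$. Bernoulli's inequality gives

$$|\kappa(0)|\le\eta,\qquad\sum_{j\ne0}|\kappa(j)|^{2p}\le4\eta^{2p}\ell^2/p\qquad(p\ge1).\tag{2.1}$$

LEMMA 2.1. *Let $Q$ be $P$, possibly followed by integrating out some variables, and let $\Theta\ge2$. Suppose that $QF$ is within $\delta\eta^{n+1}$ of a constant in $L^2$ whenever $\ell\le\Theta\lambda$. Then $\|Qf-1\|_2\le C\delta+o(1)$, where the last term tends to $0$ as $\Theta\to\infty$, uniformly in $n$ and $a$.*

PROOF. The fractional parts of the differences $T_{i+1}-T_i$ add up to $\mathrm{des}+1$. So $F=\lambda^{n+1}q^{\mathrm{des}+1}(1-q)^{-n-1}$ with $q=e^{-z}$. Extracting the coefficient of $q^a$ gives

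$$f=\frac{n!}{2\pi a^n\lambda^{n+1}}\int_{-\pi}^{\pi}e^{az}F\,d\tau .$$

By Stirling's formula, the factor multiplying $F$ has modulus at most $\sqrt n/\lambda$. The constant nearest to $Qf$ is $1$. Since $\int\eta^{n+1}d\tau\le C\lambda/\sqrt n$, the range $\ell\le\Theta\lambda$ contributes at most $C\delta$.

If $\ell>\Theta\lambda$, then $\lambda<1$, so $|1-e^{-z}|\ge c|z|$ and $|F|\le(C\eta)^{n+1}$. Since $\eta<1/\Theta$ there and $\int\eta^2d\tau\le2\pi\lambda$, this range contributes at most $C\sqrt n\,(C/\Theta)^{n-1}$. $\square$

For lower bounds we use the *Poisson model*, in which the gaps $X_{i+1}-X_i$ are independent exponentials of rate $\lambda$. In this model $E\,\mathbf e(X_{i+p}-X_i)=\zeta^p$, where
$$\zeta=(1-\mathrm i\omega)^{-1},\qquad\omega=2\pi/\lambda.$$
Put $\Xi_u=n_u^{-1/2}\sum_{D_i=u}\mathbf e(T_i)$.

LEMMA 2.2. *Take disjoint intervals of positions in the top half of $D$. To the $b$th interval attach a statistic $S_b$ of the form $|\Xi_u|^2-1$ or $\Xi_v\overline{\Xi}_u$, $u\ne v$, whose classes lie inside that interval. Assume either that $\lambda\le1$, or that each class used is a singleton or consists of at least $\lambda^2$ consecutive cards. Let $\mu_b=ES_b$ in the Poisson model. If $V=\sum|\mu_b|^2\to\infty$, then $d_D(k)\to1$.*

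PROOF. We first show that $E|\Xi_u|^4\le C$ in the Poisson model. Write $\mathbf e(X_i)=\zeta\,\mathbf e(X_{i-1})+\Delta_i$. The $\Delta_i$ are martingale differences with $\|\Delta_i\|_4\le C\min(1,1/\lambda)$.

If $\lambda\le1$, then $|\zeta|<1/2$. Iterating the recursion writes $\Xi_u$ as a bounded term plus $\sum c_i\Delta_i$ with $\sum|c_i|^2\le C$, and Burkholder's inequality applies. If $\lambda>1$, summing over a class of consecutive cards gives $(1-\zeta)\sum\mathbf e(X_i)=\sum\Delta_i+O(1)$. As $|1-\zeta|\ge c/\lambda$, we get $\|\Xi_u\|_4\le C(1+\lambda/\sqrt{n_u})$. Singletons are trivial.

Each $S_b$ depends only on the gaps inside its interval, so the $S_b$ are independent in the Poisson model. They are also independent in the uniform model. Hence $S=\operatorname{Re}\sum\bar\mu_bS_b$ has variance at most $CV$ in both models, with means $V$ and $0$ respectively.

Finally, for $h\le n/2$, the density of $(X_1,\dots,X_h)$ under the shuffle, relative to the Poisson model, is $(n)_hn^{-h}(1-y)^{n-h}e^{ny}$ with $y=X_h/a<1$. This is largest at $y=h/n$, where it is less than $2$ by Stirling's formula. So the probability of $S>V/2$ tends to $1$ under the shuffle and to $0$ in the uniform model. $\square$

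Both of our mixing times have the form $\log_2n+\frac14\log_2(A^2+B)+O_\varepsilon(1)$. Put
$$\sigma(x)=Ax^2+Bx^4,\qquad\lambda_*=(A^2+B)^{-1/4},$$
so that $1\le\sigma(\lambda_*)\le2$. It suffices to prove two statements along arbitrary sequences of decks and of $a=2^k$.

(U) If $\sigma(\lambda)\to0$, the distance tends to $0$.

(L) If $\sigma(\lambda)\to\infty$, the distance tends to $1$.

For (U), let $\Theta\to\infty$ so slowly that $\Theta^4\sigma(\lambda)\to0$. In applying Lemma 2.1 we may then assume that $\sigma(\ell)\to0$ uniformly. For (L) we may pass to subsequences. Since the distance is nonincreasing in $k$, we may also increase $k$ so that $\lambda/\lambda_*\to\infty$ as slowly as we please.

**3. Starting deck $1^{n_1},\dots,m^{n_m}$.** The multiplicities in this section are arbitrary and may come in any order. Put $n_0=n_{m+1}=1$ and

$$A=\sum_{u=0}^m\frac1{n_un_{u+1}},\qquad B=\sum_{u:\,n_u\ge2}\frac1{n_u^2}.$$

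THEOREM 3.1. *For $D=1^{n_1},\dots,m^{n_m}$,*
$$t_D(\varepsilon)=\log_2n+\tfrac14\log_2(A^2+B)+O_\varepsilon(1),$$
*where the implied constant depends only on $\varepsilon$.*

The upper bound rests on an estimate for a single class. For $j\in\mathbb Z$ and $\xi\in\mathbb Z^r$, $r\ge0$, let $\Phi_r(j;\xi)$ be the average of $\prod_{i=0}^r\kappa(j+\xi_1+\dots+\xi_i)$ over all permutations of the entries of $\xi$.

LEMMA 3.2. *If $\beta=\ell^2/(r+1)\le1$, then*

$$\sum_{(j,\xi)\ne(0,0)}|\Phi_r(j;\xi)|^2\le C\beta\eta^{2r+2},\qquad\sum_{\xi\ne0,\ \sum\xi_i=0}|\Phi_r(0;\xi)|^2\le C\beta^2\eta^{2r+2}.$$

PROOF. Write each $\kappa(j)$ as $\lambda\int_0^\infty e^{-(z+2\pi\mathrm ij)x}dx$, and let $Y$ be the sum of the $r+1$ variables of integration. Averaging over permutations turns a simplex into a cube, so
$$\Phi_r(j;\xi)=\frac{\lambda^{r+1}}{r!}\int_0^\infty e^{-(z+2\pi\mathrm ij)Y}\prod_{p=1}^r\Big(\int_0^Y\mathbf e(-\xi_px)\,dx\Big)dY.$$
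If the nonzero entries of $\xi$ are $\xi_1,\dots,\xi_d$, this equals
$$\frac1{(r)_d}\prod_{p=1}^d\frac{\lambda}{2\pi\mathrm i\xi_p}\sum_{S\subseteq\{1,\dots,d\}}(-1)^{|S|}\,\kappa\Big(j+\sum_{p\in S}\xi_p\Big)^{r+1-d}.$$

The terms with $d=0$ and $j\neq0$ are covered by (2.1). Let $d\ge1$. Since $\ell^2/(r+1-d)\le d+1$, (2.1) shows that the squared modulus of the sum over $S$, summed over $j$, is at most $4^d(4d+5)\eta^{2(r+1-d)}$. Now use $\lambda=\eta\ell$, $\sum_{x\ne0}(2\pi x)^{-2}=1/12$ and $(r)_d\ge(r/e)^d$. All $\xi$ with $d$ nonzero entries together contribute at most
$$\eta^{2r+2}\,\frac{4d+5}{d!}\,\frac{(\ell^2/3)^d}{(r)_d}\le\eta^{2r+2}\,\frac{(4d+5)(2\beta)^d}{d!}.$$
Sum over $d\ge1$ for the first bound. Only $d\ge2$ occurs in the second. $\square$

PROOF OF THEOREM 3.1, UPPER BOUND. We first remove the top class. Given the later points, it consists of $n_1$ independent uniform points of $(0,Y)$, where $Y=X_{n_1+1}$. Reduced modulo 1, each has $\chi^2$-distance at most $1/(4Y^2)$ from uniform. Also $E(1/Y)=\lambda/n_1$. By Pinsker's inequality, replacing these points by independent uniform points of the circle changes the law by at most $\lambda/\sqrt{n_1}\le\sqrt{\sigma(\lambda)}$. So we may apply Lemma 2.1 with $Q$ integrating out the top class.

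The coefficient of $\mathbf e(-\xi\cdot T)$ in $F$ is
$$\sum_{j\in\mathbb Z}\ \prod_{i=0}^n\kappa(j+\xi_1+\dots+\xi_i).$$
Call $j+\xi_1+\dots+\xi_i$ the *flow* below the $i$th card. The operator $Q$ keeps only the $\xi$ that vanish on the top class, and it averages over permutations within the other classes. Write $QF=\sum_jG_j$, where $G_j$ comes from the $j$th summand. Its coefficients contain the factor $\kappa(j)^{n_1+1}$.

Divide the classes $2,\dots,m$ into *blocks* $b=1,\dots,\nu$, from top to bottom. A singleton is joined to the next class if that class is not a singleton. Every other class is a block by itself. Call a block *marked* if it begins with a singleton. Let $s_b$ be the size of block $b$, and put $\beta_b=\ell^2/s_b$ and

$$(\alpha_b,\delta_b)=\begin{cases}(\beta_b,\ 1),&b\text{ marked},\\(\beta_b^2,\ \beta_b+1/s_b),&b\text{ unmarked}.\end{cases}$$

We claim that

$$\sum_b\alpha_b+\sum_{b\ge2}\beta_{b-1}\delta_b+\beta_\nu\le C\sigma(\ell).\tag{3.1}$$

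If block $b$ begins with class $u$, then $\alpha_b\le\ell^2/(n_un_{u+1})$ when it is marked and $\alpha_b=\ell^4/n_u^2$ when it is not. In particular $\beta_b\to0$ uniformly. Also $\beta_{b-1}\le\ell^2/n_{u-1}$. So $\beta_{b-1}\delta_b$ is at most $\ell^2/(n_{u-1}n_u)$, plus $\beta_{b-1}\beta_b\le\alpha_{b-1}+\alpha_b$ in the unmarked case. Finally $\beta_\nu\le\ell^2/n_m$. This proves (3.1).

Consider a block of size $s$ with incoming flow $j$. For $\xi\in\mathbb Z^s$, let $\Psi(j;\xi)$ be the average of $\prod_{i=1}^s\kappa(j+\xi_1+\dots+\xi_i)$ over label-preserving permutations. Put
$$W_b(j,j')=\eta^{-2s}\sum_{\xi:\ j+\sum\xi_i=j'}|\Psi(j;\xi)|^2,$$
except that in $W_b(0,0)$ we raise the term $\xi=0$, which is at most $1$, to $1$. For an absolute constant $C_0$,

$$W_b(0,0)\le1+C_0\alpha_b,\qquad\sup_{j\ne0}W_b(j,0)\le C_0\delta_b,\qquad\sup_j\sum_{j'\ne0}W_b(j,j')\le C_0\beta_b.\tag{3.2}$$

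To see this, note that for a marked block $\Psi(j;\xi)=\Phi_{s-1}(j+\xi_1;\xi_2,\dots,\xi_s)$. As a function of $\xi$, this has one entry of modulus at most $\eta^s$ at $(-j,0,\dots,0)$, where the outgoing flow is $0$. By Lemma 3.2, the remaining entries have squared norm at most $C\beta_b\eta^{2s}$. This gives (3.2) for marked blocks.

For an unmarked block, $\Psi(j;\cdot)$ is the orthogonal projection of the same function onto symmetric functions. The projection preserves the outgoing flow. When $j\ne0$, it divides the squared norm of the special entry by $s$. This gives the last two bounds. The first follows from the second part of Lemma 3.2, since $\Psi(0;\xi)=\Phi_s(0;\xi)/\kappa(0)$ and $|\kappa(0)|\ge\eta/2$.

Fix the initial flow $j$. Let $p_b$ be the $(j,0)$ entry of the matrix $W_1\cdots W_b$, and let $q_b$ be the sum of the other entries of row $j$. Set $\beta_0=0$ if $j=0$ and $\beta_0=1/(2C_0)$ otherwise, and put
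$$\bar p_b=\prod_{i\le b}(1+C_0\alpha_i+2C_0^2\beta_{i-1}\delta_i).$$
Since $2C_0\beta_b\le1$ eventually, (3.2) and induction give $p_b\le\bar p_b$ and $q_b\le2C_0\beta_b\bar p_b$. By (3.1), $p_\nu+q_\nu$ is at most $e^{C\sigma(\ell)}$ if $j=0$, and at most $C$ otherwise.

Parseval's identity gives
$$\|G_j\|_2^2\le|\kappa(j)|^{2n_1+2}\,\eta^{2(n-n_1)}\,(p_\nu+q_\nu).$$
When the constant term of $G_0$ is removed, the last factor may be replaced by $p_\nu+q_\nu-1$. So $G_0$ is within $C\eta^{n+1}\sqrt{\sigma(\ell)}$ of a constant. By (2.1), $\sum_{j\ne0}\|G_j\|_2\le C\eta^{n+1}\ell^2/n_1\le C\eta^{n+1}\sigma(\ell)$. Lemma 2.1 now proves (U). $\square$

PROOF OF THEOREM 3.1, LOWER BOUND. Call the quantities $x^2/(n_un_{u+1})$ and $x^4/n_u^2$ that make up $\sigma(x)$ its *terms*. After passing to a subsequence, one of two cases holds.

*Case 1: the largest term of $\sigma(\lambda_*)$ tends to $0$.* We may assume the same of $\sigma(\lambda)$. Then every class of size $s\ge2$ has $s\ge\lambda^2$, and hence $|\zeta|^{s-1}\le1/2$. Also $\lambda\le1$ if two singletons are adjacent.

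Note that $\zeta/(1-\zeta)=\mathrm i/\omega$. In the Poisson model, for $n_u=s\ge2$,
$$E|\Xi_u|^2-1=\frac2s\operatorname{Re}\sum_{p=1}^{s-1}(s-p)\zeta^p=\frac{2(1-\operatorname{Re}\zeta^{s-1})}{s\omega^2}\ge\frac{c\lambda^2}{s}.$$
For $n_u=r$ and $n_{u+1}=s$,
$$|E\,\Xi_{u+1}\overline\Xi_u|=\frac{|\zeta|\,|1-\zeta^r|\,|1-\zeta^s|}{\sqrt{rs}\,|1-\zeta|^2}\ge\frac{c\lambda}{\sqrt{rs}}.$$
If $r=s=1$, the inequality follows from $\lambda\le1$. Otherwise, one of $|1-\zeta^r|$ and $|1-\zeta^s|$ is at least $1/2$, and the other is at least $|1-\zeta|/2$. Thus each of these statistics has a mean whose squared modulus is at least $c$ times the corresponding term.

Discard the boundedly many terms that involve $n_0$, $n_{m+1}$ or the class of the middle card. The model is symmetric under turning the deck over, so we may assume that the top half carries at least half of what remains. Split its terms into three families: single classes, pairs with $u$ even, and pairs with $u$ odd. Lemma 2.2 applies to the family with the largest sum.

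*Case 2: the largest term of $\sigma(\lambda_*)$ is bounded below.* Then $\lambda\to\infty$. If $n_u=n_{u+1}=1$ for some $0\le u\le m$, two identifiable points of the circle, one of which may be $0$, are at distance $o(1)$ with probability tending to $1$. This proves (L).

Otherwise some class has size $s\ge2$ and $\Lambda=\lambda/\sqrt s\to\infty$. We may assume $s\le n/2$, by passing to the top or bottom class if necessary. If $s$ is bounded, the points of the class lie in an arc of length $o(1)$ with probability tending to $1$, and again we are done. So let $s\to\infty$, and increase $k$ so that $\Lambda\le\log s$.

Given its two neighbors among $X_0,\dots,X_{n+1}$, the class consists of $s$ independent uniform points of an interval of length $Y$. Here $Y/a$ is Beta$(s+1,n-s)$. So $Y\sim s/\lambda\to\infty$ in probability. The density of $Y$ is log-concave with standard deviation of order $1/\Lambda$, so it is at most $C\Lambda$. By unimodality, $Y\bmod1$ has density at most $1+C\Lambda$.

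Divide the circle into $J=\lceil\Lambda^{5/4}\rceil$ equal cells. With probability tending to $1$, $Y$ is at distance at least $2/J$ from the integers. The conditional density of the points on the circle then takes two values that differ by $1/Y$, and each is taken on a whole cell. So some cell has an expected count that differs from $s/J$ by at least $s/(2YJ)\ge\lambda/(3J)$. The variance of this count is at most $2s/J$.

By Chebyshev's inequality, with probability $1-o(1)$ some count differs from $s/J$ by at least $\lambda/(6J)$, because $J/\Lambda^2\to0$. In the uniform model, fourth moments bound the probability of this event by
$$CJ(s/J)^2(J/\lambda)^4=CJ^3/\Lambda^4\to0.\qquad\square$$

**4. Starting deck $(1,2)^n$.** In this section only, the deck has $2n$ cards. Read a rearrangement $w$ of $(1,2)^n$ as a walk from height $0$, in which a 1 steps up and a 2 steps down. Let $h_1,\dots,h_n$ be the heights from which its upward steps start. Put
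$$r(x)=\prod_{i=1}^n(x-h_i),\qquad\rho(y)=\prod_{i=1}^n(y+1+h_i).$$

THEOREM 4.1. *The probability $p_a(w)$ that an $a$-shuffle of $(1,2)^n$ results in $w$ satisfies*
$$a^{2n+1}p_a(w)=\sum_{x=0}^ax\,r(x)\rho(a-x)-\sum_{x=0}^{a-2}(x+1)\,r(x)\rho(a-2-x).$$

PROOF. The number $a^{2n}p_a(w)$ counts the assignments of the cards of $w$ to $a$ packets for which the packets, stacked in order, form $(1,2)^n$.

Let $v_1,v_2$ be a basis of $\mathbb C^2$. Let $E_1$ send $v_1$ to $v_2$ and kill $v_2$, and let $E_2$ send $v_2$ to $v_1$ and kill $v_1$. Let each act on $(\mathbb C^2)^{\otimes a}$ as the sum of its actions on the factors. Put $E_w=E_{w_{2n}}\cdots E_{w_1}$. Think of the $p$th factor as recording the label that packet $p$ expects next.

An assignment is counted exactly when each packet alternates, the first packet starts in state $v_1$, each packet ends in the state in which the next one starts, and the last ends in $v_1$. Therefore $a^{2n}p_a(w)=\operatorname{tr}(\gamma E_w\Pi)$, where $\gamma$ shifts the factors cyclically and $\Pi$ projects onto the tensors whose first factor is $v_1$. Since $\gamma$ commutes with $E_w$, summing the conjugates of $\Pi$ gives
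$$a^{2n+1}p_a(w)=\operatorname{tr}(\gamma E_wN),$$
where $N$ counts the factors equal to $v_1$.

Both $E_w$ and $N$ come from the action of $\mathfrak{gl}_2$. By Schur–Weyl duality [7], the trace is a sum over partitions of $a$ with at most two rows. Each contributes the character value of an $a$-cycle times the trace of $E_wN$ on the corresponding $\mathfrak{gl}_2$-module. That character value is $1$ for $(a)$, $-1$ for $(a-1,1)$, and $0$ for the other such partitions.

The first module consists of the forms of degree $a$ in $v_1,v_2$. The second, present for $a\ge2$, consists of the forms of degree $a-2$ twisted by the determinant, which increases $N$ by $1$. On both, $E_1=v_2\,\partial/\partial v_1$ and $E_2=v_1\,\partial/\partial v_2$. Starting from $v_1^xv_2^y$, a step from $h$ to $h+1$ contributes the factor $x-h$, and a step from $h+1$ to $h$ contributes $y+1+h$. The walk crosses each edge equally often in the two directions, so $v_1^xv_2^y$ has eigenvalue $r(x)\rho(y)$. $\square$

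Following [4], let $R$ be the equivalence relation generated by this move: choose a segment with equally many 1's and 2's, reverse it, and exchange its 1's and 2's. Theorem 4.1 of [4] is the implication (iii)⇒(i) below, and its converse was conjectured there.

THEOREM 4.2. *For two rearrangements $w,w'$ of $(1,2)^n$, the following are equivalent:*

(i) *$p_a(w)=p_a(w')$ for every $a$;*

(ii) *$w$ and $w'$ have the same multiset $\{h_1,\dots,h_n\}$;*

(iii) *$w$ and $w'$ are $R$-related.*

PROOF. Theorem 4.1 shows that (ii) implies (i). For the converse we recover $r$ from the probabilities.

Let $U(t)=\sum_{x\ge0}r(x)t^x$, a nonzero rational function. Reciprocity for polynomial sequences ([13], Section 4.2) gives $U(1/t)=-\sum_{x\ge1}r(-x)t^x$. Hence $\sum_{y\ge0}\rho(y)t^y=(-1)^{n+1}U(1/t)/t$. By Theorem 4.1, the probabilities determine the rational function
$$H(t)=(-1)^{n+1}\sum_{a\ge1}a^{2n+1}p_a(w)t^a=\big[(1-t^2)U'(t)-tU(t)\big]\,U(1/t).$$
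Put $\Omega(t)=(t^{-1}-t)U(t)U(1/t)$. Differentiation gives
$$t\,\Omega'(t)=H(t)+H(1/t).$$
So $H$ determines $\Omega$ up to an additive constant, and the identity $\Omega(1/t)=-\Omega(t)$ fixes that constant. Next,
$$\frac{tU'(t)}{U(t)}=\frac{H(t)}{\Omega(t)}+\frac{t^2}{1-t^2}$$
determines $U$ up to a scalar factor. Since $r$ is monic, it is determined, and so are its roots $h_i$. Thus (i) implies (ii).

The equivalence of (ii) and (iii) is known (see [8]), but the proof is short. A move traverses a closed subwalk backward, so it preserves the multiset of edges used. This multiset carries the same information as $\{h_i\}$.

Conversely, take two walks from $0$, not necessarily closed, with the same multiset of edges. They have the same endpoint, by the parity of vertex degrees. Suppose $w$ starts upward and $w'$ downward. If the endpoint is at most $0$, then $w'$ at some time steps from $1$ to $0$. Reversing its initial segment up to that time makes it start upward. If the endpoint is positive, treat $w$ symmetrically. In every case the first steps can be made to agree. Delete them and use induction on the length. $\square$

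By (1.1), $a^{2n}p_a(w)$ is a polynomial in $a$ of degree at most $2n$ with no constant term. So it is enough to assume (i) for $a=2,4,\dots,2^{2n}$. Combined with the count of classes in [9], the theorem shows that exactly $(n+3)2^{n-2}$ different functions $a\mapsto p_a(w)$ occur.

**5. The worst starting deck.** We return to decks of $n$ cards. Number the labels so that $n_1\ge\dots\ge n_m$, and put
$$M=\sum_{u=1}^{m-1}\frac{n_{u+1}}{n_u}.$$

THEOREM 5.1. *As $D$ ranges over all arrangements of the multiset,*
$$\max_Dt_D(\varepsilon)=\log_2n+\tfrac14\log_2(M^2+m)+O_\varepsilon(1),$$
*where the implied constant depends only on $\varepsilon$.*

In this section $\sigma(x)=Mx^2+mx^4$.

PROOF OF THE UPPER BOUND. Since $\sigma(\ell)\to0$, we have $|z|\le2\ell\to0$. Write $K=(\lambda/z)(1+g)$. Then $g$ has mean zero, and $g(t)=z(\frac12-t)+O(|z|^2)$ on $[0,1)$. So, with $\theta=C\ell$, we have $|g|\le\theta$, and the even part of $g$ is bounded by $\theta^2$. As $|\lambda/z|\le\eta$, Lemma 2.1 reduces (U) to showing that, uniformly,
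$$\Big\|P\prod_{i=0}^n\big(1+g(T_{i+1}-T_i)\big)-1\Big\|_2\to0.$$

Add a card in position $0$ with a new label $m+1$, put $n_{m+1}=1$, and regard the $n+1$ cards as a cycle. By rotation invariance we may let $T_0=T_{n+1}$ be a uniform variable without changing the norm.

Expand the product. The term that uses every edge of the cycle is bounded by $\theta^{n+1}$ and may be dropped. Every other term is $g_{\mathcal I}=\prod_{I\in\mathcal I}g_I$. Here $\mathcal I$ is a family of vertex-disjoint *arcs*, meaning paths in the cycle with at least two cards, and $g_I$ is the product of $g$ over the edges of $I$.

If $I$ consists of two cards with the same label, replace $g_I$ by its even part. This does not change $Pg_{\mathcal I}$. Give such an arc *order* $2$, and give every other arc order $|I|-1$. Then $|g_I|\le\theta^{\operatorname{order}(I)}$, and $g_I$ integrates to zero in the variable of either end card.

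Let $\Sigma=\sum_{\mathcal I}g_{\mathcal I}$, which has mean $1$. We have
$$\|P\Sigma\|_2^2=\sum_{\mathcal I,\mathcal J}E_h\langle g_{\mathcal I},g_{\mathcal J}\circ h\rangle,$$
where $h$ is a uniform label-preserving permutation. Picture $\mathcal I$ on an upper copy of the deck, $\mathcal J$ on a lower copy, and $h$ as a matching between the copies. The inner product vanishes unless every end card of every arc is matched to a card that lies in an arc.

Define a *diagram* to be a pair $\mathcal I,\mathcal J$ together with a label-preserving partial matching between the cards of their arcs that covers all end cards. Call the matched pairs *links*. A given set of links, $k_u$ of them with label $u$, belongs to $h$ with probability
$$\prod_u1/(n_u)_{k_u}\le\prod_u(e/n_u)^{k_u}.$$
Give a diagram the weight $\theta^p\prod_u(e/n_u)^{k_u}$, where its *order* $p$ is the total order of its arcs. Then $\|P\Sigma\|_2^2$ is at most the total weight of all diagrams. Weights multiply over connected components, so
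$$\|P\Sigma-1\|_2^2\le e^\Gamma-1,$$
where $\Gamma$ is the total weight of the nonempty connected diagrams.

We first bound the connected diagrams of order $p$. Such a diagram has $N\le2p$ cards in its arcs. Every arc meets at least two links, so some link can be removed without disconnecting the diagram. Call it the root. Encode the diagram as follows.

1. Record the label $u$ of the root and its upper card. The $n_u$ choices of card cancel the factor $1/n_u$ in the weight of the root.
2. Explore from this card without using the root. Whenever a new arc is entered, record the numbers of its cards before and after the point of entry. There are at most $4^N$ such sequences of numbers.
3. For each card reached, record whether it has a nonroot link not yet recorded, and if so record its partner. For a card of label $v$ there are at most $n_v$ partners, each with weight $e/n_v$. So each card contributes a factor at most $1+e$.
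4. Record the lower card of the root, in at most $N$ ways.

The total weight in order $p$ is therefore at most $(m+1)(C\theta)^p$. The orders $p\ge4$ contribute at most $Cm\theta^4$.

If $p\le3$, one copy carries only a two-card arc, with distinct labels $u<v$. The other copy then carries a single arc, with two or three cards and end labels $u,v$. There are at most $4n_v$ arcs of the second kind. Let $N_{uv}$ count those of the first kind, so that $\sum_uN_{uv}\le2n_v$. These diagrams contribute at most
$$C\theta^2\sum_{u<v}\frac{N_{uv}\,n_v}{n_un_v}\le C\theta^2\sum_{v=2}^{m+1}\frac{n_v}{n_{v-1}}\le C\theta^2(M+1).$$
Hence $\Gamma\to0$, which proves (U). $\square$

PROOF OF THE LOWER BOUND. Suppose first that $m\to\infty$. Then $\lambda_*\to0$, and we may assume that $\lambda\to0$. Thus $|\zeta|\sim\lambda/(2\pi)$ and $\operatorname{Re}\zeta^2\sim-\lambda^2/(4\pi^2)$.

If $M\lambda^2\to\infty$, choose a residue class modulo 6 whose members $u$ with $5\le u<m$ satisfy $\sum n_{u+1}/n_u\ge(M-4)/6$. For each such $u$ form the segment
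$$(u-1)^{n_{u-1}-n_{u+1}},\ u^{n_u-n_{u+1}},\ (u-1,u,u+1)^{n_{u+1}},$$
and stack these segments on top of the deck. They fit in the top half, since the unused classes $u-4,u-3,u-2$ are at least as large as the three used. Each card labeled $u+1$ directly follows a card labeled $u$, and is at distance at least 2 from all other such cards. So, in the Poisson model,
$$E\,\Xi_{u+1}\overline\Xi_u=\sqrt{n_{u+1}/n_u}\,\big(\zeta+O(|\zeta|^2)\big).$$
Lemma 2.2 applies with $V\ge c(M-4)\lambda^2$.

If instead $M\lambda^2$ is bounded, then $m\lambda^4\to\infty$ and $M=o(m)$. There are at most $M+1$ singletons, so eventually $n_u\ge2$ for all $u\le m/2$. Stack the segments $(u-1,u)^{n_u}$, for $u\le m/2$ divisible by 4, on top of the deck. They fit in the top half, since $4n_u\le n_{u-3}+\dots+n_u$. Now
$$E|\Xi_u|^2-1=2(1-1/n_u)\operatorname{Re}\zeta^2+O(|\zeta|^4),$$
and Lemma 2.2 applies with $V\ge cm\lambda^4$.

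It remains to treat bounded $m$, for which $\lambda\to\infty$. Let $s=n_2\le n_1$. If $s$ is bounded, put a card labeled 2 on top. Its point lies within $o(1)$ of $0$ with probability tending to $1$, which proves (L).

Otherwise we may assume $\lambda=o(s)$. Put $r=\lfloor\lambda/2\rfloor$ and $\nu=\lfloor s/r\rfloor$. Begin the deck with $\nu$ segments, each chosen to be $1^r,2^r$ or $2^r,1^r$ by a fair coin, and fix the rest of the deck. Given the $T_i$,
$$Z=\sum_{D_i=2}\mathbf e(T_i)=\text{constant}+\sum_{b=1}^\nu\pm Z_b,$$
with independent signs. Here $2Z_b$ is the difference of the sums of $\mathbf e(T_i)$ over the two halves of segment $b$.

Uniformly for $q\le2r$, we have $E|X_{p+q}-X_p-q/\lambda|=o(1)$. So the two halves nearly fill opposite semicircles, and $|Z_b|\sim2r/\pi$ in probability, uniformly in $b$. By Markov's inequality, with probability tending to $1$ at least $\nu/2$ of the $Z_b$ have modulus at least $r/2$. Then at least $\nu/4$ of the real parts, or of the imaginary parts, exceed $r/3$ in absolute value.

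Erdős [6] proved that a randomly signed sum of $N$ reals of absolute value at least $x$ lies in a given interval of length $x$ with probability $O(N^{-1/2})$. Therefore
$$\Pr\big(|Z|\le r^{1/4}\sqrt s\big)\le C\nu^{-1/2}\big(1+r^{-3/4}\sqrt s\big)+o(1)\to0.$$
The same bound holds for some fixed outcome of the coins. In the uniform model $E|Z|^2=s$, so this event has probability tending to $1$. $\square$

**6. Card games.** Take $m$ labels, each repeated $s$ times, so that $n=ms$. Up to $O_\varepsilon(1)$, Theorems 3.1 and 5.1 give the mixing times

$$\log_2\max\big(m^{3/2},\,m^{5/4}s^{1/2}\big)\quad\text{(sorted deck)},\qquad\log_2\big(m^{3/2}s\big)\quad\text{(worst deck)}.$$

For $s=1$, both reduce to the time of Bayer and Diaconis. For a sorted deck with a fixed number of ranks, as in a blackjack shoe, the time is $\frac12\log_2n$. For the sorted red and black deck this is half the separation mixing time found in [1]. As long as $s\le\sqrt m$, the extra copies add only a bounded number of shuffles for the sorted deck. Beyond that point the term $B$, which enters $\sigma$ at a higher order in $1/a$, sets the mixing time.

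We have not made the additive constants explicit, so the theorems do not give numbers for 52 cards. As an illustration only, the main terms of Theorem 3.1 are $8.56$ for 52 distinct cards and $6.01$ for the blackjack deck $1^4,\dots,13^4$. The distances tabulated in [5] for these two decks are likewise between two and three shuffles apart.

Two questions from [4] are not settled here. One is the analogue of Theorem 4.2 for the starting deck $1^n,2^n$, that is, the converse of Theorem 3.1 of [4]. The other is the total variation mixing time when distinct cards are dealt into hands, as in bridge.
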